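# Exact heteroskedastic intervals for replicated experiments: a continuous solution of the Behrens–Fisher problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exact confidence intervals for a linear combination of normal means, each observed with replication and each with its own unknown variance. The intervals have the form sought by Welch and by Wald: the usual estimate, plus or minus a function of the sample variances. Linnik and co-authors ruled out sufficiently regular functions, but whether any such function exists has remained open. Even without the interval form, exact non-randomized invariant regions were known in general only for two samples whose sizes have opposite parity. Starting from the reduction of a replicated Gaussian likelihood to averages and within-site sums of squares, we obtain a differential equation shared by all null densities. We then use oscillating perturbations generated by that equation to remove the randomization from the Bartlett–Scheffé test without changing its level. The result is an exact interval for any number of samples, any sizes of at least two, and any level. For two samples, not both of size two, the half-width can be continuous. The associated tests are unbiased, with power uniformly as close as desired to that of Scheffé's $t$ test.

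## 1 Introduction

Comparing two treatments, or two configurations of a stochastic simulator, is among the most routine tasks in statistics. When the noise level is common to both, Student's interval has exactly its nominal coverage. When the levels differ, replication supplies an estimate of each, but the distribution of the studentized difference depends on their unknown ratio. Removing that dependence is the problem of Behrens (1929) and Fisher (1935).

The standard answers each give something up. Welch's (1947) interval is approximate. The fiducial interval, whose validity was recently proved by Taraldsen (2026), is conservative. The solution of Bartlett and Scheffé (1943) is exact, but it depends on an arbitrary ordering of the replicates, so it is in effect randomized. Welch (1947) and Wald (1955) asked for an exact interval whose half-width depends on the sample variances alone. Linnik (1968) showed that the half-width cannot be too regular, which leaves its existence undecided.

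We answer the question affirmatively, in two steps. The first is algebraic and rests on the classical reduction to sample means and variances. Binois, Gramacy and Ludkovski (2018) similarly use the Woodbury identity to split a replicated Gaussian likelihood, without approximation, into within-site sums of squares and a term in the site averages. The same variances govern both pieces. In our setting this ties the natural parameters together, so that all null densities solve one differential equation. Following Wijsman (1958), the equation generates perturbations of a test that preserve its level.

The second step is analytic. We choose perturbations that oscillate rapidly in the variance ratios, and that keep the rejection probability increasing in the size of the estimated contrast. Adding them one after another drives a randomized test to a non-randomized threshold test. The iteration is a form of convex integration, due to Nash (1954), with a convergence argument modeled on De Lellis and Székelyhidi (2009). For two samples the differential equation is a wave equation. This lets us move small errors to where they can be absorbed, and yields a continuous threshold.

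Section 2 sets up the problem and reviews earlier solutions. Section 3 develops the perturbations, and Section 4 gives the two existence theorems. Section 5 discusses what remains. Supporting proofs are in the appendices.

## 2 Intervals under replication and heteroskedasticity

At each of $n\ge2$ sites we observe $a_i\ge 2$ replicates $y_i^{(j)}\sim\mathcal N(\mu_i,\sigma_i^2)$, all independent. The target is $\Delta=\sum_i c_i\mu_i$, with known $c_i\neq0$. The classical case is $n=2$ and $c=(1,-1)$.

**Replicates:** Let $\bar y_i$ be the site average and $s_i^2=a_i^{-1}\sum_j(y_i^{(j)}-\bar y_i)^2$. Put
$$D=\sum_i c_i\bar y_i,\qquad u_i=c_i^2s_i^2,\qquad \tau_i=c_i^2\sigma_i^2/a_i,\qquad m_i=a_i-1 .$$
For the vectors $u$ and $\tau$, let $|\cdot|$ denote the sum of the coordinates. Then, independently,
$$D\sim\mathcal N(\Delta,|\tau|),\qquad u_i\sim\tau_i\chi^2_{m_i}. \tag{1}$$
Given $\alpha\in(0,1)$, a *solution* is a Borel function $h:(0,\infty)^n\to[0,\infty)$ such that $h(\rho u)=\rho^{1/2}h(u)$ for $\rho>0$, and
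$$\mathbb P\{|D-\Delta|\le h(u)\}=1-\alpha\qquad\text{for all }\Delta,\tau. \tag{2}$$

It helps to work with tests of $\Delta=0$. Write $w=D^2$. A function of $(u,w)$ is *scale free* if it depends only on $\bar u=u/|u|$ and $t=w/|u|$. Supports of such functions are taken in these coordinates, with $\bar u$ in the open simplex and $t>0$. A *rule* is a scale-free rejection probability $\phi(u,w)\in[0,1]$. It is *exact* if $\mathbb E\phi=\alpha$ whenever $\Delta=0$. Solutions correspond to exact rules of the form $1\{w>h(u)^2\}$.

We compare power functions through $\|g\|_*=\sup_{\Delta,\tau}|\mathbb Eg|$. Throughout, $m=\min_i m_i$ and $M=(1+\sum_i m_i)/2$, and $C$ is a positive constant that may change between uses.

### 2.1 Non-randomized solutions

Welch (1947) posed the one-sided form of (2) for general $n$, and derived a formal series for $h$. Wald (1955) studied two samples of equal size. Wilks (1940) had announced that exact intervals do not exist, but no proof appeared. Linnik, Shalaevskii and Romanovskaya later proved non-existence under differentiability or Lipschitz conditions on $h$. See Linnik (1968), and the reviews by Pfanzagl (1974) and Lehmann and Romano (2005, Section 6.6).

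The closest positive result is that of Linnik, Romanovskii and Sudakov (1964); see also Kagan and Shalaevskii (1964). For $n=2$, with $a_1$ and $a_2$ of opposite parity, it gives an exact $\{0,1\}$-valued rule. The parity condition makes $M$ an integer, so that the null densities can be expanded in partial fractions. Bol'shev's entry in the *Encyclopedia of Mathematics* records equal parity as open. Moreover, that construction imposes no monotonicity in $|D|$, so it does not supply intervals. To our knowledge, existence in (2) has been unresolved for either parity.

### 2.2 Randomized solutions

Let $\eta_i\in\mathbb R^m$ hold the first $m$ coordinates of a uniform unit vector in $\mathbb R^{m_i}$, independently of each other and of the data. Then $\sqrt{u_i}\,\eta_i\sim\mathcal N_m(0,\tau_iI)$, so
$$V=\Big\|\sum_i\sqrt{u_i}\,\eta_i\Big\|^2\sim|\tau|\,\chi^2_m ,$$
independently of $D$. The Bartlett–Scheffé test refers $mw/V$ to the $F_{1,m}$ distribution. Let $\phi_{\rm BS}$ be its rejection probability given $(u,w)$. We start from a smoothed version.

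**Lemma 2.1.** *Let $\varepsilon>0$. There are $0<\ell_1<\ell_2\le\infty$ and a smooth function $H$, equal to one on $[0,\ell_1]$, with $H'<0$ on $(\ell_1,\ell_2)$ and limit zero at $\ell_2$, and vanishing thereafter, such that*
$$\phi_0(u,w)=\mathbb E\{H(V/w)\mid u,w\}$$
*is a smooth exact rule with $\|\phi_0-\phi_{\rm BS}\|_*\le\varepsilon$. We may take $\ell_2$ finite or infinite, as we please.*

The proof is in Appendix A.1. The theorem of Dvoretzky, Wald and Wolfowitz (1951) would remove the randomization if there were finitely many null distributions. Here there is a continuum of them, and monotonicity in $w$ must survive as well.

## 3 Level-preserving perturbations under replication

Suppose for a moment that the site means are Gaussian with covariance $\mathbf K_n$. Let $\mathbf Y$ stack all $N=\sum_i a_i$ observations, with covariance $\mathbf K_N+\boldsymbol\Sigma_N$, and let $\bar{\mathbf Y}$ stack the averages. The identity of Binois et al. (2018) reads
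$$\mathbf Y^\top(\mathbf K_N+\boldsymbol\Sigma_N)^{-1}\mathbf Y=\sum_i\frac{a_is_i^2}{\sigma_i^2}+\bar{\mathbf Y}^\top\{\mathbf K_n+\mathrm{Diag}(\sigma_i^2/a_i)\}^{-1}\bar{\mathbf Y}.$$
Take $\mathbf K_n$ to be a growing multiple of the projection onto $c^\perp$, which leaves the means free subject to $\Delta=0$. The right side tends to $\sum_iu_i/\tau_i+w/|\tau|$. This agrees with (1), by which the null density of $(u,w)$ is proportional to $\omega e_\tau$, where
$$\omega=w^{-1/2}\prod_iu_i^{m_i/2-1},\qquad e_\tau=\exp\Big\{-\frac12\Big(\sum_i\frac{u_i}{\tau_i}+\frac w{|\tau|}\Big)\Big\}.$$
There are $n+1$ statistics but only $n$ variances. With $\partial_i=\partial/\partial u_i$, direct differentiation gives
$$\mathcal Pe_\tau=0\quad\text{for all }\tau,\qquad \mathcal P=\partial_1\cdots\partial_n-\partial_w\sum_i\prod_{j\ne i}\partial_j. \tag{3}$$

Integration by parts then shows that functions of the form $\mathcal PF/\omega$ have null mean zero, which is Wijsman's device. We need it for oscillations in the phase
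$$\xi=\tfrac12\sum_{i<n}\log(u_i/u_n),$$
which does not involve $w$.

**Lemma 3.1.** *Let $A$ be smooth and scale free, with compact support. For each $\lambda\ge1$ there is a smooth scale-free $g_\lambda$, supported in the support of $A$, such that $\mathbb Eg_\lambda=0$ whenever $\Delta=0$. The difference $g_\lambda-A\cos(\pi\lambda\xi)$ and its $t$-derivative are uniformly $O(1/\lambda)$.*

Such oscillations also leave the power almost unchanged.

**Lemma 3.2.** *Let $G(u,w,\theta)$ be smooth. Suppose it is scale free with compact support in $(u,w)$, and has period two and mean zero in $\theta$. Then $\|G(u,w,\lambda\xi)\|_*=O(1/\lambda)$.*

For two samples the structure is more explicit. Define
$$x=\xi=\tfrac12\log\frac{u_1}{u_2},\qquad \cosh z=\frac{u_1+u_2+w}{2\sqrt{u_1u_2}} .$$
These coordinates range over the wedge $\mathcal W=\{z>|x|\}$, and $z$ increases with $w$ at fixed $u$. In terms of $p=z-x$ and $q=z+x$, the wedge is $(0,\infty)^2$.

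**Lemma 3.3.** *For $n=2$, the null density of $(x,z)$ is proportional to $\varpi k_s$, where $s=\log(\tau_2/\tau_1)$ and*
$$\varpi=\frac{e^{(m_1-m_2)x/2}\sinh^{1-M}z}{(\cosh z-\cosh x)^{1/2}},\qquad k_s=\Big(\frac{\sinh z}{\cosh z+\cosh(x+s)}\Big)^M .$$
*Moreover $Lk_s=0$, where*
$$L=\partial_z^2-\partial_x^2-\Lambda=4\partial_p\partial_q-\Lambda,\qquad \Lambda=M(M-1)/\sinh^2z .$$
*Consequently $LF/\varpi$ has null mean zero for every $F\in C_c^\infty(\mathcal W)$.*

The three lemmas are proved in Appendix A.2. The factorization of the null density in $p$ and $q$ also underlies the work of Linnik et al. (1964). The wave equation holds for either parity.

## 4 Exact heteroskedastic intervals

### 4.1 Removing the randomization

**Theorem 4.1.** *For all $n\ge2$, $a_i\ge2$, $\alpha\in(0,1)$ and $\varepsilon>0$, there is a solution $h$ of (2) such that $h(u)\le C|u|^{1/2}$ and*
$$\big\|1\{w>h(u)^2\}-\phi_{\rm BS}\big\|_*\le\varepsilon .$$

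Conditioning on $u$ shows that the power of this test increases with $|\Delta|$, so it is unbiased. Taking $n=2$ settles the equal parity case. By symmetry of $D-\Delta$, the same $h$ solves Welch's one-sided equation at level $\alpha/2$.

*Proof.* Take $\phi_0$ from Lemma 2.1 with $\ell_2=\infty$. Let $X$ be the set of $\bar u$ for which no sum $\sum_i\pm\sqrt{\bar u_i}$ vanishes. It is open and has full measure. On it $\mathbb P(V=0\mid u)=0$, since either some $\eta_i$ has no atoms or all are signs. Put
$$t_+(\bar u)=\Big(\sum_i\sqrt{\bar u_i}\Big)^2\Big/\ell_1,\qquad \Omega=\{\bar u\in X,\ 0<t<t_+(\bar u)\}.$$
The essential supremum of $V/|u|$ given $u$ is $\ell_1t_+$. Hence $\partial_t\phi_0>0$ on $\Omega$, and $\phi_0=1$ for $t\ge t_+$. By Dini's theorem, $\phi_0\to0$ as $t\downarrow0$, locally uniformly on $X$.

Choose $\psi_j\in C_c^\infty(X)$ with $0\le\psi_j\le1$ and $\psi_j\to1$ pointwise. Choose $\kappa_j\in C_c^\infty(0,1)$ with $|\kappa_j'|\le1/2$ and $\kappa_j(v)\to v(1-v)/4$ uniformly. Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to $L^2$ of one fixed null distribution.

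Suppose $\phi_j$ is a smooth exact rule, equal to $\phi_0$ off a compact subset of $\Omega$, with $\partial_t\phi_j>0$ on $\Omega$. Then $A_j=\psi_j(\bar u)\kappa_j(\phi_j)$ has compact support in $\Omega$. Apply Lemma 3.1 to $A_j$, call the result $g_j$, and put $\phi_{j+1}=\phi_j+g_j$. On the support of $A_j$,
$$\partial_t\phi_{j+1}=\{1+\psi_j\kappa_j'(\phi_j)\cos(\pi\lambda\xi)\}\,\partial_t\phi_j+O(1/\lambda),$$
which is positive for large $\lambda$. Thus $\phi_{j+1}$ increases in $t$ and agrees with $\phi_0$ near both ends of $(0,t_+)$. It is therefore a rule, and it is exact. By Lemma 3.2 we may also take $\lambda$ so large that
$$\|g_j\|_*\le2^{-j}\varepsilon,\qquad |\langle g_j,\phi_i\rangle|\le2^{-j}\ \ (i\le j),\qquad \|g_j\|_2^2\ge\tfrac12\|A_j\|_2^2-2^{-j}.$$

The norms $\|\phi_j\|_2$ are at most one, and
$$\|\phi_{j+1}\|_2^2-\|\phi_j\|_2^2=\|g_j\|_2^2+2\langle g_j,\phi_j\rangle .$$
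So these norms converge, and $\|A_j\|_2\to0$. For $l>j$,
$$\|\phi_l-\phi_j\|_2^2=\|\phi_l\|_2^2-\|\phi_j\|_2^2-2\sum_{i=j}^{l-1}\langle g_i,\phi_j\rangle ,$$
so $(\phi_j)$ is Cauchy. A subsequence converges almost everywhere to a Borel rule $\phi_\infty$. Since $\|A_j\|_2\to0$, we have $\phi_\infty(1-\phi_\infty)=0$ almost everywhere.

For almost every $\bar u$, the function $\phi_\infty(\bar u,\cdot)$ is an almost everywhere limit of nondecreasing functions. Hence, almost everywhere,
$$\phi_\infty=1\{t>t_*(\bar u)\},\qquad t_*=\int_0^{t_+}(1-\phi_\infty)\,dt\le n/\ell_1 .$$
All distributions in the model have densities, so dominated convergence shows that $\phi_\infty$ is exact and that $\|\phi_\infty-\phi_{\rm BS}\|_*\le3\varepsilon$. Take $h(u)^2=|u|\,t_*(\bar u)$ and relabel $\varepsilon$. ∎

### 4.2 A continuous half-width

The function just constructed may be discontinuous everywhere. For two samples, that can be avoided.

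**Theorem 4.2.** *Let $n=2$ and $(a_1,a_2)\ne(2,2)$. The solution in Theorem 4.1 can be chosen continuous on $(0,\infty)^2$, with $h(u)=0$ only when $u_1=u_2$.*

The idea is to confine the randomization to a band between two curves, and then to shrink the band. Call a smooth exact rule $\phi$ on $\mathcal W$ *banded* if it extends continuously by zero to $\partial\mathcal W$ and there are continuous functions $z_-<z_+$ on $\mathbb R$ such that:

- $z_-(0)=0$, and $z_-(x)>|x|$ for $x\ne0$;
- $\phi=0$ for $z\le z_-$, $\phi=1$ for $z\ge z_+$, and $\partial_z\phi>0$ in between.

The map $(x,z)\mapsto(x,\phi)$ is then a continuous bijection from the closed band onto $\mathbb R\times[0,1]$. By compactness over bounded sets of $x$, its inverse $z=Q(x,v)$ is continuous.

**Lemma 4.1.** *Under the conditions of Theorem 4.2, for every $\varepsilon>0$ there is a banded rule $\phi$ with $\|\phi-\phi_{\rm BS}\|_*\le\varepsilon$, and with $\phi=1$ for all $t$ above a constant.*

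To shrink a band we write its randomization as an average of narrower ones. A *splitting* is a smooth function $\Psi(v,x,\theta)$ of $v\in[0,1]$ and $x\in\mathbb R$, of period two in $\theta$, with the following properties:

1. Its mean over $\theta$ is $v$.
2. There are continuous functions $0\le v_-(x,\theta)<v_+(x,\theta)\le1$, with $v_-(0,\theta)=0$, such that $\Psi=0$ for $v\le v_-$, $\Psi=1$ for $v\ge v_+$, and $\partial_v\Psi>0$ in between.
3. $\Psi=v$ for large $|x|$, and also for $(v,x)$ in a neighborhood of $(0,0)$, for all $\theta$.

**Lemma 4.2.** *Let $\phi$ be banded and let $\Psi$ be a splitting. For all large $\lambda$ there is a banded rule $\tilde\phi$ with edges*
$$\tilde z_\pm(x)=Q\big(x,v_\pm(x,\lambda x)\big),$$
*and $\|\tilde\phi-\phi\|_*=O(1/\lambda)$.*

Both proofs are in Appendix B. The rule $\Psi(\phi,x,\lambda x)$ has the stated edges but is only nearly exact. The wave equation lets us repair it inside its own band.

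*Proof of Theorem 4.2.* Fix a smooth step $\gamma$ that vanishes on $(-\infty,0]$, equals one on $[1,\infty)$, and has $\gamma'>0$ on $(0,1)$. We use two splittings.

*Away from $x=0$.* Let $\beta(v)=\gamma(v+1)-\gamma(v)$ and
$$\beta_r(\theta)=r^{-1}\sum_{k\in\mathbb Z}\beta\{(\theta+2k)/r\}.$$
This is a probability density on $\mathbb R/2\mathbb Z$, positive exactly within distance $r$ of zero, and $\beta_2\equiv1/2$. Given a compact set $I\not\ni0$, choose a smooth $r(x)\in(0,2]$ that equals a small constant $r_0$ on $I$, and equals $2$ near zero and for large $|x|$. Then
$$\Psi(v,x,\theta)=\int_{-v}^v\beta_{r(x)}(\theta+v')\,dv'$$
is a splitting. For $|\theta|\le1$ it has $v_-=\max(0,|\theta|-r)$ and $v_+=\min(1,|\theta|+r)$. Since $Q$ is uniformly continuous on $I\times[0,1]$, a small $r_0$ makes the new band as thin as we wish over $I$.

*At $x=0$.* Fix small numbers $v_0,d\in(0,1/2)$. Choose a smooth $T(x,\theta)\in[v_0,1]$, of period two in $\theta$, with $T(0,0)=v_0$. For $\theta\in[-1,1]$, require $T=1$ unless $|x|\le1$ and $|\theta|\le d$. Choose a smooth periodic density $\nu(\theta)$ that vanishes for $|\theta|\le1/2$. Put
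$$B=(1-v)\,\gamma\{(v-T)/v_0\},\qquad \Psi=v+B-\nu(\theta)\int_{-1}^1B(v,x,\theta')\,d\theta'.$$
Where $\nu=0$ we have $1-\Psi=(1-v)[1-\gamma\{(v-T)/v_0\}]$. Elsewhere $B=0$, and $\partial_v\Psi\ge1/2$ if $d$ is small enough given $v_0$. So $\Psi$ is a splitting with $v_-=0$ and $v_+=\min(1,T+v_0)$. The new upper edge at $x=0$ is $Q(0,2v_0)$, which tends to zero with $v_0$.

Start from Lemma 4.1. At stage $j$, apply Lemma 4.2 with both splittings in turn. Make the band thinner than $1/j$ at $x=0$ and on $1/j\le|x|\le j$, while changing the power by at most $2^{-j}\varepsilon$.

The bands are nested, so their edges converge pointwise to one function $z_*$. This function is both an increasing and a decreasing limit of continuous functions, hence it is continuous. The rules converge almost everywhere to $1\{z>z_*(x)\}$, which is exact by dominated convergence and within $2\varepsilon$ of $\phi_{\rm BS}$ in $\|\cdot\|_*$. Finally $z_*(x)>|x|$ for $x\ne0$, so
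$$h(u)^2=2\sqrt{u_1u_2}\,\{\cosh z_*(x)-\cosh x\}$$
has the required properties. ∎

*Remark 4.1.* Very short intervals cannot be avoided, as is known from Linnik (1968). We recall the argument. For $\tau=(r,1-r)$, exactness of $\phi$ says that
$$\int\phi\,\{(1-r)\bar u_1+r\bar u_2+r(1-r)t\}^{-M}\omega(\bar u,t)\,d\bar u_1\,dt=C\alpha\,r^{m_1/2-M}(1-r)^{m_2/2-M}.$$
Both sides are analytic for $0<\operatorname{Re}r<1$. At $r=1/2+iy$ the right side has exact order $y^{-M-1/2}$ as $y\to\infty$. If $\phi$ vanished for all small $t$, the left side would be $O(y^{-2M})$, a contradiction. So $h(u)/|u|^{1/2}$ has essential infimum zero for every two-sample solution. Theorem 4.2 confines the zeros of $h$ to one value of the variance ratio.

## 5 Discussion

We have shown that the equation of Welch and Wald has an exact solution for every number of samples, all sample sizes of at least two, and every level. Two ingredients were combined: the exact reduction of a replicated likelihood, and an iteration that trades randomization for rapid variation in the variance ratios. For two samples, Theorem 4.2 shows that the regularity conditions in Linnik's non-existence theorem cannot be relaxed to continuity.

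These are existence results, and we do not propose the intervals for routine use. Their half-widths are highly oscillatory, and their power approximates that of the Bartlett–Scheffé test rather than Welch's. We have not obtained continuity for $n\ge3$ or for $a_1=a_2=2$. It would be interesting to find the best Hölder exponent of a solution. It would also be interesting to start the iteration from a more powerful randomized rule.

## A Supporting the perturbations

### A.1 Proof of Lemma 2.1

Let $\Xi$ be an independent variable whose density is smooth on $\mathbb R$ and positive exactly on $(0,1)$, or exactly on $(0,\infty)$. For $d>0$ put $H(v)=\mathbb P(\log v<l+d\,\Xi)$, with $H(0)=1$. This $H$ has the stated shape, with $\ell_2$ finite or infinite respectively. The $\eta_i$ are bounded, so $\phi_0$ is smooth by differentiation under the expectation.

Let $S=\log V-\log w$. The powers of $\phi_0$ and $\phi_{\rm BS}$ are $\mathbb P(S<l+d\,\Xi)$ and $\mathbb P(S<l_*)$, for a constant $l_*$. Under $\Delta=0$, the law of $S$ is fixed and has a positive density. So a unique $l$ makes $\phi_0$ exact, and $l\to l_*$ as $d\to0$.

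For every $(\Delta,\tau)$, the density of $S$ is bounded by the maximum density of $\log\chi_m^2$, because $V$ is independent of $w$. The two powers therefore differ by at most $\mathbb E\min\{1,C|l+d\,\Xi-l_*|\}$, which tends to zero. ∎

### A.2 Proofs of the lemmas in Section 3

*Proof of Lemma 3.1.* Let $\mathrm{c}_n(\theta)$ be a periodic $n$-fold antiderivative of $\cos(\pi\theta)$. The product
$$\varsigma=\prod_i\partial_i\xi=-\frac{n-1}{2^n\prod_iu_i}$$
never vanishes. Put
$$F=\lambda^{-n}\omega A\,\varsigma^{-1}\mathrm{c}_n(\lambda\xi),\qquad g_\lambda=\mathcal PF/\omega .$$
The functions $\omega$ and $F$ are homogeneous of degrees $M-n-1$ and $M-1$, so $g_\lambda$ is scale free.

Since $\partial_w\xi=0$, the only term of order $\lambda^0$ in $g_\lambda$ arises when $\partial_1\cdots\partial_n$ falls entirely on $\mathrm{c}_n$. That term is $A\cos(\pi\lambda\xi)$. Every other term is a negative power of $\lambda$, times a fixed smooth compactly supported scale-free function, times a bounded function of $\lambda\xi$. This gives both estimates.

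Now multiply $F$ by a smooth radial cutoff that removes distances below $d$ and above $1/d$ from the origin. The product has compact support in the open orthant. By (3) and integration by parts, its image under $\mathcal P$ is orthogonal to $e_\tau$. The cutoff changes the integral by $O(d^{M-1-n}d^{n+1})=O(d^M)$ near the origin, and by an exponentially small amount near infinity. Letting $d\to0$ gives $\int g_\lambda\,\omega e_\tau=0$. ∎

*Proof of Lemma 3.2.* Write $G=\partial_\theta G_1$, with $G_1$ periodic, scale free and compactly supported. With $l=\log u_1$,
$$\frac{d}{dl}G_1(u,w,\lambda\xi)=\frac\lambda2\,G(u,w,\lambda\xi)+(u_1\partial_1G_1)(u,w,\lambda\xi).$$
The variable $l$ is independent of the other coordinates. Its density is a translate of the density $f$ of $\log\chi^2_{m_1}$. Integration by parts gives
$$\frac\lambda2|\mathbb EG|\le\sup|G_1|\int|f'|+\sup|u_1\partial_1G_1| ,$$
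and the right side is finite and free of $(\Delta,\tau)$. ∎

*Proof of Lemma 3.3.* By scale invariance take $|\tau|=1$. Substitute $u_1=\rho e^x$, $u_2=\rho e^{-x}$ and $w=2\rho(\cosh z-\cosh x)$, with Jacobian $4\rho^2\sinh z$. Then $e_\tau=e^{-\rho J}$, where $J=\cosh z+\cosh(x+s)$, and the total power of $\rho$ is $M-1$. Integrating out $\rho$ gives the stated density.

For $K=J^{-M}$, the identity $\sinh^2z-\sinh^2(x+s)=J\{\cosh z-\cosh(x+s)\}$ yields
$$K_{zz}-K_{xx}=M^2\{\cosh z-\cosh(x+s)\}J^{-M-1}=-2M\coth z\,K_z-M^2K .$$
Substituting $K=k_s/\sinh^Mz$ gives $Lk_s=0$. The last assertion follows because $L$ is formally self-adjoint. ∎

## B Supporting continuity

### B.1 Proof of Lemma 4.2

Put $\Phi(x,z,\theta)=\Psi(\phi(x,z),x,\theta)$ and $\phi_\lambda=\Phi(x,z,\lambda x)$. The rule $\phi_\lambda$ has the stated edges, and $\partial_z\Phi>0$ wherever $0<\Phi<1$.

The function $G=\varpi(\Phi-\phi)$ has mean zero in $\theta$. The closed band meets $\partial\mathcal W$ only at the vertex, where $\phi\to0$. So by property 3, $G$ is supported in a square $(p,q)\in[\delta,R]^2$ with $\delta>0$.

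**The error is small.** Let $F$ be the periodic mean-zero solution of $F_{\theta\theta}=-G$. Evaluating at $\theta=\lambda x$,
$$G=L\{\lambda^{-2}F(x,z,\lambda x)\}+\lambda^{-1}G_1,\qquad G_1=2F_{x\theta}-\lambda^{-1}LF ,$$
where in $G_1$ the operator $L$ acts with $\theta$ fixed. The function $G_1$ again has mean zero and support in the square. Its derivatives in $(x,z,\theta)$ are bounded uniformly in $\lambda\ge1$. Seven such steps give
$$\varpi(\phi_\lambda-\phi)=LF_\lambda+E,\qquad \|E\|_{C^3}=O(\lambda^{-4}), \tag{4}$$
with $F_\lambda$ and $E$ smooth and supported in the square.

**The error can be moved.** For a point $(p_0,q_0)$, consider the Volterra equation, with oriented integrals,
$$4F(p,q)=\int_{p_0}^p\int_{q_0}^q(E+\Lambda F)\,dq'\,dp' .$$
Picard iteration converges on compact rectangles in $\mathcal W$. Differentiating the equation shows that $F$ is smooth, that $LF=E$, and that $\|F\|_{C^3}\le C\|E\|_{C^3}$ on any fixed compact set.

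The choices $(p_0,q_0)=(R,R)$, $(\delta,R)$ and $(R,\delta)$ give solutions $F_0$, $F_+$ and $F_-$. Inspecting the iterates shows that they are supported, respectively, in
$$\{p\le R,\ q\le R\},\qquad\{p\ge\delta,\ q\le R\},\qquad\{p\le R,\ q\ge\delta\}.$$
For $0<d\le\delta/4$, put $\zeta=\gamma(3\phi_\lambda-1)$ and $\psi=\gamma\{(x+d)/(2d)\}$, and define
$$F^*=\zeta F_0+(1-\zeta)\{\psi F_++(1-\psi)F_-\},\qquad E'=E-LF^* .$$

The terms $\psi F_+$ and $(1-\psi)F_-$ are supported in $[\delta/2,R+\delta]^2$. The term $\zeta F_0$ is supported in $(0,R]^2\cap\{\phi_\lambda\ge1/3\}$. This set stays away from $\partial\mathcal W$, because $\phi_\lambda=\phi$ off the square and $\phi$ vanishes on the boundary. So $E$ and $F^*$ are supported in a compact set $\mathcal K\subset\mathcal W$ that depends on neither $\lambda$ nor $d$.

Since $z_-(0)=0$ and $v_-(0,\theta)=0$, we can fix $d$ so small that $\Phi>0$ on $\mathcal K\cap\{|x|\le d\}$ for all $\theta$. Also $\|\zeta\|_{C^3(\mathcal K)}=O(\lambda^3)$, which gives $\|E'\|_{C^1}=O(1/\lambda)$.

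**The correction fits in the band.** Where $\phi_\lambda>2/3$, the function $F^*$ locally equals $F_0$. Where $\phi_\lambda<1/3$ and $|x|>d$, it locally equals $F_+$ or $F_-$. In both cases $E'=0$. So on the support of $E'$, the point $(x,z,\lambda x)$ lies in
$$\{(x,z)\in\mathcal K,\ \Phi\le2/3\}\cap\big(\{\Phi\ge1/3\}\cup\{|x|\le d\}\big).$$
Modulo the period, this is a fixed compact set on which $0<\Phi<1$. Hence $\Phi$ and $\partial_z\Phi$ have positive lower bounds there.

For large $\lambda$, the function $\tilde\phi=\phi_\lambda-E'/\varpi$ therefore has the same edges as $\phi_\lambda$, and a positive $z$-derivative between them. By (4),
$$\varpi(\tilde\phi-\phi)=L(F_\lambda+F^*),$$
so $\tilde\phi$ is exact by Lemma 3.3. It equals $\phi$ off a compact set, and so is banded. The power bound follows from Lemma 3.2 and the bound on $E'$. ∎

### B.2 Proof of Lemma 4.1

Label the samples so that $m_1\ge m_2=m$; then $m_1\ge2$. Take $\phi_0$ with $\ell_2<\infty$. Normalize $u_1u_2=1$, so that $w=4\sinh(p/2)\sinh(q/2)$.

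By rotation invariance, given $u$, the variable $V$ has the law of $e^x\|\eta_1-e^{-x}\mathbf e\|^2$ for a fixed unit vector $\mathbf e$. The law of $\eta_1$ has no atoms. Its support is the unit sphere if $m_1=m$, and the unit ball otherwise, so it is connected.

It follows that $\phi_0\le\mathbb P(V\le\ell_2w\mid u,w)$ tends to zero at $\partial\mathcal W$. It also follows that $V$ has an interval $[V_-,V_+]$ as its support. Here $V_+=4\cosh^2(x/2)$ and $V_-=4\sinh^2(x/2)$, except that $V_-=0$ when $m_1>m$ and $x>0$. Thus $\phi_0=0$ for $w\le V_-/\ell_2$, $\phi_0=1$ for $w\ge V_+/\ell_1$, and $\partial_z\phi_0>0$ in between.

If $m_1=m$, the rule $\phi_0$ is banded and we are done. Suppose $m_1>m$. The only defect is that the band touches the boundary $p=0$. We remove thin layers along that boundary and compensate inside the band.

**Two estimates.** The density of $\eta_1$ on the unit ball is $f(\eta)=C(1-\|\eta\|^2)^{(m_1-m)/2-1}$. With $\varrho=(we^{-x})^{1/2}$,
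$$\phi_0=\varrho^m\int_{\mathbb R^m}H(\|\mathbf y\|^2)\,f(e^{-x}\mathbf e+\varrho\mathbf y)\,d\mathbf y. \tag{5}$$
The same formula gives $w\partial_w\phi_0$ if $H(v)$ is replaced by $v|H'(v)|$.

First, for $x$ in a compact subset of $(0,\infty)$ and small $p$, formula (5) shows that $\phi_0$ is $p^{m/2}$ times a smooth function of $(x,\sqrt p)$.

Second, fix a small $b\in(0,1)$. On the cone $|x|\le bz$ we have $\cosh z-1\ge b^{-2}(\cosh x-1)$, so $\phi_0>0$ there. In the cone near the vertex, $\varrho\asymp z$. Restrict $\mathbf y$ to a small fixed ball about $-\ell\mathbf e$, where $\ell_1<\ell^2<\ell_2$. The argument of $f$ then lies inside the unit ball, at distance of order $z$ from the sphere. Hence, in the cone near the vertex,
$$z\,\partial_z\phi_0\ge C^{-1}z^{m+(m_1-m)/2-1}=C^{-1}z^{M-3/2}. \tag{6}$$

**Removing the layers.** Choose smooth functions $\kappa_j(x)\in[-1,1]$, $j\ge1$, each equal to $-1$ off a compact subset of $(0,\infty)$. Let these subsets form a locally finite family in $(0,\infty)$, and let $\max_j\kappa_j>0$ there. Starting from $\phi^{(0)}=\phi_0$, put
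$$\phi^{(j)}=\phi^{(j-1)}\gamma\{p/d_j-\kappa_j(x)\},\qquad E_j=\varpi(\phi^{(j-1)}-\phi^{(j)}).$$
The numbers $d_j\in(0,1)$ are chosen successively. Constants below may depend on $j$ and on earlier choices, but not on $d_j$.

The new factor differs from one only where $p\le2d_j$ and $q$ lies in a fixed interval $[\delta,R]$. For small $d_j$, this set lies in $\{\phi_0<1/3,\ x>bz\}$. For any fixed $J$, write
$$[g]=\max_{i+k\le J}|(p\partial_p)^i(q\partial_q)^kg| .$$
The first estimate above gives $[E_j]\le Cd_j^{m/2}p^{-1/2}$. Also $[\Lambda]\le C/q^2$.

**Compensating.** For $g$ vanishing when $q\ge R$, let
$$\mathcal Ig=-\frac14\int_0^p\int_q^\infty g=-\frac{pq}4\int_0^1\int_1^\infty g(rp,r'q)\,dr'\,dr .$$
The second form shows that $[\mathcal Ig]\le C\int_0^p\int_q^\infty[g]$. By induction, the $l$th term of $F_j=\sum_{l\ge0}(\mathcal I\Lambda)^l\mathcal IE_j$ has $[\,\cdot\,]$ at most $Cd_j^{m/2}p^{1/2}(Cp/q)^l/l!$. So $F_j$ is smooth, vanishes for $q\ge R$, and satisfies
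$$LF_j=E_j,\qquad [F_j]\le Cd_j^{m/2}p^{1/2}e^{Cp/q}. \tag{7}$$
Put
$$F_j^*=\{1-\gamma(3\phi_0-1)\}\,\gamma\Big(\frac12+\frac{x}{2bz}\Big)F_j,\qquad E_j'=E_j-LF_j^* .$$

On the support of $F_j^*$, the ratio $p/q$ is bounded, $k_s\le Cq^M$, and $|\partial_qF_j^*|\le Cp^{1/2}/q$. Multiplying $F_j^*$ by $\gamma(p/d-1)$ gives a compactly supported function, to which Lemma 3.3 applies. The extra term this creates in $\int k_sLF_j^*$ is $O(d^{1/2})$. Letting $d\to0$, we find that $E_j/\varpi$ and $E_j'/\varpi$ have equal null means.

As in Appendix B.1, $E_j'$ vanishes outside
$$\mathcal C=\{\phi_0\le2/3\}\cap\big(\{\phi_0\ge1/3\}\cup\{|x|\le bz\}\big).$$
This set lies in the band of $\phi_0$ and avoids all the removed layers. Apart from the cone near the vertex, the support of $E_j'$ lies in a compact part of $\mathcal C$ that does not depend on $d_j$. There $\partial_z\phi_0$ is bounded below, and (7) makes all derivatives of $E_j'/\varpi$ of order $d_j^{m/2}$.

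In the cone near the vertex, $p\asymp q\asymp z$ and $\varpi\asymp z^{-M}$. There (7) gives
$$|E_j'/\varpi|+z|\partial_z(E_j'/\varpi)|\le Cd_j^{m/2}z^{M-3/2},$$
which matches (6). Note that $M>3/2$.

We can therefore choose $d_j\to0$ so small that
$$|\partial_z(E_j'/\varpi)|\le2^{-j-1}\partial_z\phi_0,\qquad \sup|E_j/\varpi|+\sup|E_j'/\varpi|\le2^{-j}\varepsilon .$$
We also require $E_j'/\varpi$ to have $C^j$ norm at most $2^{-j}$ on the $j$th set of a compact exhaustion of $\mathcal W$. Then
$$\phi=\lim_j\phi^{(j)}+\sum_jE_j'/\varpi$$
is smooth, has null mean $\alpha$, tends to zero at $\partial\mathcal W$, and is uniformly within $\varepsilon$ of $\phi_0$.

On $\mathcal C$ we have $\partial_z\phi\ge\frac12\partial_z\phi_0>0$. Elsewhere $\phi$ is $\phi_0$ times a factor that is nondecreasing in $z$. So $\phi$ is a banded rule. Its edges are those of $\phi_0$, except that for $x>0$ the lower edge is
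$$z_-(x)=x+\max_jd_j\kappa_j(x).$$
This is continuous, exceeds $x$, and tends to zero as $x\downarrow0$. Relabeling $\varepsilon$ completes the proof. ∎

## References

Behrens, W. U. (1929). Ein Beitrag zur Fehlerberechnung bei wenigen Beobachtungen. *Landwirtschaftliche Jahrbücher*, 68, 807–837.

Binois, M., Gramacy, R. B., and Ludkovski, M. (2018). Practical heteroskedastic Gaussian process modeling for large simulation experiments. *Journal of Computational and Graphical Statistics*, 27, 808–821. arXiv:1611.05902.

Bol'shev, L. N. Behrens–Fisher problem. In *Encyclopedia of Mathematics*.

De Lellis, C. and Székelyhidi, L. (2009). The Euler equations as a differential inclusion. *Annals of Mathematics*, 170, 1417–1436.

Dvoretzky, A., Wald, A., and Wolfowitz, J. (1951). Elimination of randomization in certain statistical decision procedures and zero-sum two-person games. *Annals of Mathematical Statistics*, 22, 1–21.

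Fisher, R. A. (1935). The fiducial argument in statistical inference. *Annals of Eugenics*, 6, 391–398.

Kagan, A. M. and Shalaevskii, O. V. (1964). The Behrens–Fisher problem on the existence of similar regions in an algebra of sufficient statistics. *Doklady Akademii Nauk SSSR*, 155.

Lehmann, E. L. and Romano, J. P. (2005). *Testing Statistical Hypotheses*, 3rd ed. Springer.

Linnik, Yu. V. (1968). *Statistical Problems with Nuisance Parameters*. American Mathematical Society.

Linnik, Yu. V., Romanovskii, I. V., and Sudakov, V. N. (1964). A non-randomized homogeneous test in the Behrens–Fisher problem. *Doklady Akademii Nauk SSSR*, 155.

Nash, J. (1954). $C^1$ isometric imbeddings. *Annals of Mathematics*, 60, 383–396.

Pfanzagl, J. (1974). On the Behrens–Fisher problem. *Biometrika*, 61, 39–47.

Scheffé, H. (1943). On solutions of the Behrens–Fisher problem, based on the $t$-distribution. *Annals of Mathematical Statistics*, 14, 35–44.

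Taraldsen, G. (2026). Validity of the Behrens–Fisher solution. arXiv:2611.06987.

Wald, A. (1955). Testing the difference between the means of two normal populations with unknown standard deviations. In *Selected Papers in Statistics and Probability*. McGraw-Hill.

Welch, B. L. (1947). The generalization of "Student's" problem when several different population variances are involved. *Biometrika*, 34, 28–35.

Wijsman, R. A. (1958). Incomplete sufficient statistics and similar tests. *Annals of Mathematical Statistics*, 29, 1028–1045.

Wilks, S. S. (1940). On the problem of two samples from normal populations with unequal variances (abstract). *Annals of Mathematical Statistics*, 11, 475–476.
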